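\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathfrak F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\grad}{\nabla_{\!\xi}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Es}{\operatorname{Es}}

\begin{document}

\title[Random walk on the dynamical uniform spanning tree]{Random walk on the dynamical uniform spanning tree: the critical exponent in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

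\begin{abstract}
A random walk moves at rate $1$ along the edges of a uniform spanning tree of a large $d$-dimensional torus, while each edge of the tree is resampled at rate $\mu$. This is the $q\to0$ member of the family of critical random-cluster dynamics whose $q=1$ member is critical dynamical percolation. We prove that, up to powers of $\log(1/\mu)$, the diffusion constant is $\mu^{5/18}$ for $d=2$, $\mu^{(1+\beta)/(3+2\beta)}$ for $d=3$, and $\mu^{1/2}$ for $d\ge4$, where $\beta$ is the growth exponent of loop-erased random walk. We also determine the mean squared displacement at all times. The lower bound rests on an exact formula for the conductivity of the lattice after a thinned spanning tree has been contracted.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=(\Z/n\Z)^d$ be the discrete torus, with $d\ge2$, $n\ge3$ and $N=n^d$ vertices. The \emph{dynamical uniform spanning tree} $(T_t)$ is the following Markov chain on the spanning trees of $\T$. Each edge $z$ of the current tree is updated at rate $\mu\le1/e$. At an update, $z$ is deleted and replaced by a uniformly chosen edge of $\T$ that joins the two resulting components (possibly $z$ itself). The uniform measure is reversible, and we take it as the law of $T_0$. The walk starts at $0$. At rate $1$ it picks one of its $2d$ neighbors at random, and it moves there if the connecting edge lies in the current tree. We write $X_t\in\Z^d$ for the lift of its position.

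The same walk on dynamical Bernoulli percolation was introduced by Peres, Stauffer, and Steif \cite{PSS15}, who found that its diffusion constant has order $\mu$ below $p_c$. Gu, Jiang, Peres, Shi, Wu, and Yang \cite{GJPSWY} showed that it has order $1$ above $p_c$, and that at $p_c$ it is at most a positive power of $\mu$ when $d=2$ or $d\ge11$. This raises the problem of finding the exponent with which a critical environment slows down the walk. Zuo and Peres \cite{ZP} recently solved it in the mean-field range $d\ge11$, where the exponent is $3/4$. Its value in lower dimensions is unknown. Even in the plane it should involve the resistance exponent of critical clusters, for which no formula is available.

In this paper we solve the corresponding problem for the spanning tree in all dimensions. These include the dimensions $d=2,3$, where the behavior is not mean-field, and the upper critical dimension $d=4$. Let $\beta=\beta(d)$ be the growth exponent of loop-erased random walk. Thus $\beta=5/4$ for $d=2$ \cite{Ken00}, $\beta\in(1,5/3]$ for $d=3$ \cite{Shi}, and $\beta=2$ for $d\ge4$. Set
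\begin{equation}
D:=\min\{d,4\},\qquad \kappa:=\frac{D+\beta-2}{D+2\beta},\qquad \tau:=\mu^{-\frac{D+\beta}{D+2\beta}}.
\end{equation}

\begin{theorem}\label{t:main}
Fix $d\ge2$. There is a constant $C=C(d)$ such that for every $\mu\in(0,1/e]$ and all $n\ge n_0(d,\mu)$,
\begin{equation}
\frac{\mu^\kappa\,t}{C[\log(1/\mu)]^{C}}\le \E|X_t|^2\le C[\log(1/\mu)]^{C}\mu^\kappa\,t,\qquad\forall t\ge\tau .
\end{equation}
\end{theorem}

Before time $\tau$ the walk has the subdiffusive exponent of a frozen tree. The next result covers both regimes and contains Theorem \ref{t:main}.

\begin{theorem}\label{t:all}
Fix $d\ge2$. There is a constant $C=C(d)$ such that for every $\mu\in(0,1/e]$, all $n\ge n_0(d,\mu)$ and all $t\ge1$, with $s:=\min\{t,\tau\}$,
\begin{equation}
\frac1{C[\log(3s)]^{C}}\le\frac{\E|X_t|^2}{t^{2/(D+\beta)}+\mu^\kappa t}\le C[\log(3s)]^{C}.
\end{equation}
\end{theorem}

\begin{remark}
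Every edge changes its state at mean rate at most $2\mu$, so the environments have subsequential local limits as $n\to\infty$. These limits are stationary dynamics on the uniform spanning forest of $\Z^d$. Both theorems hold for the walk in any such limit, because $n_0$ does not depend on $t$ and $|X_t|$ is dominated by a Poisson variable.
\end{remark}

\begin{remark}
The uniform spanning tree is a $q\to0$ limit of the random-cluster model \cite{Hag}, and the same is true of the dynamics. In the heat-bath chain with $p^2\ll q\ll p\ll1$, the first move out of a spanning tree is typically the deletion of an edge. Each deletion has rate about $q/p$ and is quickly repaired by a uniform edge of the cut. Dynamical percolation is the heat-bath chain with $q=1$.
\end{remark}

\medskip
\noindent{\bf Notations.}
Constants $c,C\in(0,\infty)$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$. We write $T$ for a uniform spanning tree of $\T$, $d_T$ for its graph distance, $B_T(x,r)$ for the balls of $d_T$, and $B(x,r)$ for $\ell^\infty$ balls. Paths in trees are self-avoiding. The proofs use a large integer $L$, and we put
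\[
\ell:=L^\beta,\qquad V:=L^D,\qquad \rho:=\lceil\ell\log^2L\rceil .
\]
We always assume that $L\ge L_0(d)$ and that $n$ is large in terms of $L$. The symbol $\Lambda$ stands for $(\log L)^C$, with an exponent that may change at each appearance, while $\Lambda_0,\Lambda_1,\Lambda_2$ are fixed powers of $\log L$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-k})$ for every $k$. Intersecting polynomially many translates of an event preserves this property.

\subsection{Diffusion constant}
The limit $\sigma^2:=\lim_{t\to\infty}t^{-1}\E|X_t|^2$ exists; see \eqref{eq:GK} below. Write $\approx$ for equality up to constants and powers of $\log(1/\mu)$. For large $n$, Theorem \ref{t:main} gives the following.
\begin{itemize}
\item When $d=2$, we have $\sigma^2\approx\mu^{5/18}$ and $\tau=\mu^{-13/18}$.
\item When $d=3$, we have $\sigma^2\approx\mu^{(1+\beta)/(3+2\beta)}$ and $\tau=\mu^{-(3+\beta)/(3+2\beta)}$. The numerical estimate $1.624$ for $\beta$ puts $\kappa$ near $0.420$.
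\item When $d\ge4$, we have $\sigma^2\approx\mu^{1/2}$ and $\tau=\mu^{-3/4}$.
\end{itemize}
We expect that the logarithms can be removed when $d\ne4$, but we do not prove this. Our lower bound uses the determinantal structure of the tree, and it does not give the exponent for Bernoulli percolation in dimensions $2\le d\le10$.

\subsection{Overview and structure}
A portion of the tree of intrinsic diameter $\ell$ has Euclidean diameter about $L$ and about $V$ vertices. The walk needs time $V\ell$ to cross it, and a branch of length $\ell$ is cut after time $1/(\mu\ell)$. The two times agree when $\mu V\ell^2=1$. This suggests that $\sigma^2\approx L^2/(V\ell)=\mu^\kappa$.

For the upper bound (Section \ref{s:upper}), we compare the mean squared displacement with a variational problem. The test function is a barycenter with weights $e^{-d_T/\ell}$. It is almost constant on short dangling branches, and only about $\ell$ edges influence it.

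For the lower bound (Section \ref{s:lower}), one has to show that the updates connect the portions of size $L$ well enough to carry a current to infinity. This would normally call for a near-critical theory, with estimates on how large clusters touch and a renormalization argument. We use an identity instead. Delete each edge of $T$ with probability $1/\ell$, and contract the remaining pieces inside the torus. The mean conductivity of the resulting network is $\ell$ in every dimension, up to an exponentially small error (Lemma \ref{l:identity}). Given the pieces, $T$ is a uniform spanning tree of that network. A spectral gap inequality then shows that a test function of low energy is nearly determined by the pieces. The Aldous--Broder algorithm converts such a function into a potential on the contracted network, and the identity bounds its energy from below.

\subsection{Related works}
Dynamical percolation goes back to H\"aggstr\"om, Peres, and Steif \cite{HPS}. Besides the papers mentioned above, the walk on it was studied by Peres, Sousi, and Steif \cite{PSS20} in the supercritical phase. Lelli and Stauffer \cite{LS} treated the dynamical random-cluster model at small $p$, and Biskup and Rodriguez \cite{BR} proved an invariance principle for degenerate dynamical conductances. The closest work to ours is \cite{ZP}. It also starts from the variational formula of Kipnis and Varadhan \cite{KV} and De Masi, Ferrari, Goldstein, and Wick \cite{DFGW}, and it uses cluster barycenters as test functions below $p_c$. Its lower bound glues two high-dimensional clusters and is unrelated to ours.

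The walk on a frozen spanning tree was analyzed by Barlow and Masson \cite{BM11} for $d=2$, by Angel, Croydon, Hernandez-Torres, and Shiraishi \cite{ACHS} for $d=3$, by Halberstam and Hutchcroft \cite{HH} for $d=4$, and by Hutchcroft \cite{Hut} for $d\ge5$. The walk dimension $D+\beta$ in Theorem \ref{t:all} is the one found in those papers. The chain $(T_t)$ is known in computer science as the bases-exchange or down-up walk, and we use the bound on its spectral gap due to Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV}. Lemma \ref{l:identity} is a relative of the martingale that Li and Schild \cite{LSc} obtain by contracting and deleting edges according to a random spanning tree. The cycle expansion in its proof is classical; compare Kenyon \cite{Ken11}.

\section{Upper bound: proof of the second inequality in Theorem \ref{t:all}}\label{s:upper}

\subsection{Mean squared displacement: a variational estimate}
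For an oriented edge $(x,y)$, let $\xi(x,y)\in\{-1,0,1\}$ be the first coordinate of the step from $x$ to $y$. For any two vertices, let $\xi_T(x,y)$ be the sum of $\xi$ along the path from $x$ to $y$ in $T$. For $g:\T\to\mathbb R$ and an oriented edge $(x,y)$, put
\[
\grad g(x,y):=\xi(x,y)+g(y)-g(x).
\]
In sums of squares, each edge is counted with one orientation only.

For a function $h$ of the tree and $z\in T$, let $\Var_zh$ be the conditional variance of $h(T^z)$ given $T$, where $T^z$ is the result of one update of $z$. Grouping the pairs $(T,z)$ according to the forest $T-z$ shows that, for any function $\tilde h$ of that forest,
\begin{equation}\label{eq:varz}
\frac12\,\E\sum_{z\in T}\big(h(T^z)-h(T)\big)^2=\E\sum_{z\in T}\Var_zh\le\E\sum_{z\in T}\big(h(T)-\tilde h(T-z)\big)^2 .
\end{equation}
A \emph{test function} is a function $f(x,T)$ that is invariant under simultaneous translations of $x$ and $T$. We set
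\[
\|f\|^2:=\E f(0,T)^2,\qquad \cD(f):=\frac1N\,\E\sum_{e\in T}\grad f(e)^2,\qquad \cN(f):=\E\sum_{z\in T}\Var_zf(0,\cdot).
\]
The next lemma is a standard consequence of reversibility \cite{KV,DFGW}.

\begin{lemma}\label{l:var}
For $t>0$, let $\mathcal K(t):=\inf_f\{t\,\cD(f)+t\mu\,\cN(f)+\|f\|^2\}$, where $f$ ranges over test functions. Then $\mathcal K(t)\le\E|X_t|^2\le8d\,\mathcal K(t)$.
\end{lemma}

\begin{proof}
By translation invariance we may start the walk at a uniform vertex, so that the chain $Z_t$ formed by the walk on $\T$ and the tree is stationary and reversible. Let $\cL$ be its generator, $Y_t$ the first coordinate of the displacement, and $\psi$ the local drift of $Y$. By symmetry, $\E|X_t|^2=d\,\E Y_t^2$. By \eqref{eq:varz}, the process $Y^f_t:=Y_t+f(Z_t)-f(Z_0)$ accumulates squared jumps at mean rate
\[
Q(f)=d^{-1}\cD(f)+2\mu\,\cN(f)=Q(0)-4\langle\psi,f\rangle+2\langle f,-\cL f\rangle .
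\]
Time reversal gives $\E[Y_t\psi(Z_t)]=-\E[Y_t\psi(Z_0)]=-\int_0^t\langle\psi,e^{s\cL}\psi\rangle\,ds$. Since $\frac{d}{dt}\E Y_t^2=Q(0)+2\E[Y_t\psi(Z_t)]$, we obtain
\begin{equation}\label{eq:GK}
\E Y_t^2=tQ(0)-2\int_0^t(t-s)\langle\psi,e^{s\cL}\psi\rangle\,ds .
\end{equation}
The integrand is nonnegative. The same computation for $Y^f$ therefore gives $\E(Y^f_t)^2\le tQ(f)$. Hence $\E Y_t^2\le2tQ(f)+8\|f\|^2$, which proves the upper bound.

For $\lambda\ge0$ we have $\int_0^t(t-s)e^{-\lambda s}ds\le t/(\lambda+t^{-1})$. With the test function $f=(t^{-1}-\cL)^{-1}\psi$, \eqref{eq:GK} thus yields
\[
\E Y_t^2\ge tQ(0)-2t\langle\psi,f\rangle=tQ(f)+2\|f\|^2,
\]
which proves the lower bound.
\end{proof}

\subsection{Intrinsic balls}
We use Wilson's algorithm \cite{Wil,BLPS} and two results of Feder and Mihail \cite{FM}; see also \cite[Chapters 4 and 10]{LP}. First, the uniform spanning tree is \emph{negatively associated}: decreasing functions of disjoint sets of edges are negatively correlated. Second, identifying vertices of the graph makes the tree stochastically smaller. As $n\to\infty$, the tree $T$ converges locally to the uniform spanning forest $\F$ of $\Z^d$ \cite{Pem,BLPS}. Estimates on events that depend on a box whose size is a function of $L$ may therefore be proved for $\F$.

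\begin{proposition}\label{p:balls}
There is $\Lambda_0=(\log L)^C$ such that w.o.p., for all $r\in[1,L^2]$,
\begin{equation}\label{eq:balls}
B_T(0,r^\beta)\subset B(0,\Lambda_0r)\qquad\text{and}\qquad \Lambda_0^{-1}r^D\le|B_T(0,r^\beta)|\le\Lambda_0r^D .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat the polynomially many values of $r$ for which $r^\beta$ is an integer. For $d=2,3$ it is known that, for all $r,\lambda\ge1$,
\[
\p\big(B_\F(0,r^\beta)\not\subset B(0,\lambda r)\big)+\p\big(|B_\F(0,r^\beta)|\le r^d/\lambda\big)\le C\exp(-c\lambda^{c}).
\]
For $d=2$ this is \cite[Theorems 1.1(a) and 1.2]{BM11}, together with the fact that the growth function of loop-erased walk has order $r^{5/4}$ \cite{Law}. For $d=3$ see \cite[Theorem 1.6 and Sections 5--6]{ACHS}. The upper bound on the volume follows from the inclusion.

Now let $d\ge4$. Sharper estimates are known for $d\ge5$ \cite{BJ}, but we give an argument that also covers $d=4$. Generate $\F$ by Wilson's algorithm rooted at infinity. Each vertex $x$ then has a ray $\gamma^x$, distributed as the loop-erasure of a simple random walk from $x$. Any path in $\F$ is the union of initial segments of the rays of its two endpoints.

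\smallskip
\emph{Step 1: the inclusion.} We use an observation from \cite{Hut,HS}. Let $\gamma$ be the loop-erasure of a simple random walk $S$, which is either run forever or stopped on hitting a given set. Given $\gamma$, the loop erased at $\gamma_i$ equals any prescribed loop of length $j$ with probability at most $(2d)^{-j}$. So it has length $j\ge1$ with probability at most $\p(S_j=S_0)\le Cj^{-2}$. Truncating the lengths at $Ck$ and applying Markov's inequality, we get
\begin{equation}\label{eq:loops}
\p\big(S\text{ visits every }\gamma_i,\ i\le k,\text{ by time }m_k\,\big|\,\gamma\big)\ge\tfrac12,\qquad m_k:=\lceil Ck\log(2k)\rceil .
\end{equation}
Consequently $\p(\max_{i\le k}|\gamma^x_i-x|>u)\le C\exp(-cu^2/m_k)$. Take $k=r^2$ and $u=r\log^2L$. A union bound over $x\in B(0,k)$ gives the inclusion.

\smallskip
\emph{Step 2: the upper bound on the volume.} Let $U=B_\F(0,k)$. Run Wilson's algorithm from $0,y_1,\dots,y_{i-1}$, and let $F$ be the forest obtained. If $y_1,\dots,y_{i-1}\in U$, then the set $F\cap U$, which is determined by $F$, has at most $i(k+1)$ vertices. For $y_i$ to lie in $U$, its loop-erased walk must end in $F\cap U$ after at most $k$ steps. By \eqref{eq:loops} and the symmetry of the walk, the conditional probabilities of these events sum over $y_i$ to at most $2(m_k+1)|F\cap U|$. Thus $\E|U|^j\le j!\,(Ck^2\log(2k))^j$ for all $j$, and $|U|\le\Lambda k^2$ w.o.p.

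\smallskip
\emph{Step 3: the lower bound on the volume.} Let $r\in[8,L^2]$ be an integer, and let $G$ be the Green function of $\Z^d$. For $\varphi\ge0$, the Markov property gives $\E(\sum_t\varphi(S_t))^j\le j!\,\|G\varphi\|_\infty^j$. We have $\|G\varphi\|_\infty\le Cr^2$ for $\varphi=\mathbf 1_{B(w,r)}$, and $\|G\varphi\|_\infty\le C\log r$ for $\varphi=G(w,\cdot)\mathbf 1_{B(w,r)}$. Put $\Lambda_1=\log^3L$. Then w.o.p.\ every ray $\eta=\gamma^x$ with $x\in B(0,L^6)$ satisfies
\begin{equation}\label{eq:regular}
|\eta\cap B(w,r)|\le\Lambda_1r^2,\qquad\sum_{z\in\eta\cap B(w,r)}G(w,z)\le\Lambda_1,\qquad\forall w\in B(0,L^6).
\end{equation}

Fix a path $\eta$ from $0$ of length $k=\lceil\Lambda_1^3r^2\rceil$ that satisfies \eqref{eq:regular}. By averaging, some translate of the grid $\bigcup_i\{x:x_i\in r\Z\}$ is at distance at least $r/4$ from at least $ck$ vertices of $\eta$. For each component $Q$ of the complement of this grid, let $Y_Q$ count the vertices that are joined to $\eta$ by a forest path inside $Q$. Given $\eta\subset\F$, the forest dominates the one in which $\eta$ and the grid are wired to a single vertex.

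Under the wired law the $Y_Q$ are independent. Moreover $\E Y_Q=\sum_{y\in Q}h(y)$, where $h(y)$ is the probability that a walk from $y$ hits $\eta$ before leaving $Q$. Let $G_Q$ be the Green function killed outside $Q$. By \eqref{eq:regular} and the strong Markov property,
\[
h(y)\le\sum_{z\in\eta\cap Q}G_Q(y,z)\le\Lambda_1h(y).
\]
The sum $\sum_yG_Q(y,z)$ is at most $Cr^2$, and it is at least $cr^2$ if $z$ is at distance at least $r/4$ from the grid. Hence $\E Y_Q\le C\Lambda_1r^4$ and $\sum_Q\E Y_Q\ge c\Lambda_1^2r^4$. Running Wilson's algorithm from $y$ and then from $y'$ gives
\[
\E Y_Q^2\le\sum_{y,y'\in Q}\Big(h(y)h(y')+\sum_{z\in Q}G_Q(y,z)h(z)G_Q(y',z)\Big)\le C\Lambda_1r^4\,\E Y_Q .
\]
The lower-tail bound for sums of independent nonnegative variables now shows that
\[
\p\Big(\sum_QY_Q\le\frac12\sum_Q\E Y_Q\Big)\le\exp\Big(-\frac{(\sum_Q\E Y_Q)^2}{8\sum_Q\E Y_Q^2}\Big)\le e^{-c\Lambda_1}.
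\]

We may sum over $\eta$, because $\sum_\eta\p(\eta\subset\F)\le(2k+1)^d$. So w.o.p.\ at least $r^4$ vertices are joined to the first $k$ steps of $\gamma^0$ by paths that stay in cubes of side $r$. These paths have length at most $2\Lambda_1r^2$ by \eqref{eq:regular}. Therefore $|B_\F(0,4\Lambda_1^3r^2)|\ge r^4$ w.o.p. Apply this with $\lfloor r/(2\Lambda_1^{3/2})\rfloor$ in place of $r$. If that number is less than $8$, the required bound is trivial.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proposition}\label{p:upper}
There is a test function $f$ with $V\ell\,\cD(f)+\ell^{-1}\cN(f)+\|f\|^2\le\Lambda L^2$.
\end{proposition}

\begin{proof}
Put $w(x,y):=e^{-d_T(x,y)/\ell}$. For a subtree $F\subset T$ containing $x$, define
\[
b(x,F):=\frac{\sum_{y\in F}w(x,y)\,\xi_T(x,y)}{\sum_{y\in F}w(x,y)},\qquad f(x,T):=b(x,T).
\]
Let $\nu_x$ be the probability measure on $\T$ proportional to $w(x,\cdot)$. Since $|B_T(x,k)|\le(2k+1)^d$, we have deterministically
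\begin{equation}\label{eq:tail}
\sum_{y\notin B_T(x,\rho)}w(x,y)\,d_T(x,y)^3\le1 .
\end{equation}
The denominator in $b(x,F)$ is at least $1$, so
\[
|b(x,F)|\le K_x:=1+\max_{y\in B_T(x,\rho)}|\xi_T(x,y)|.
\]
We always have $K_x\le\rho+1$, and $K_x\le\Lambda L$ w.o.p.\ by Proposition \ref{p:balls}. In particular, $\|f\|^2\le\E K_0^2\le\Lambda L^2$.

Next, let $F_z$ be the component of $0$ in $T-z$. Then
\[
f(0,T)-b(0,F_z)=\sum_{y\notin F_z}\nu_0(y)\big(\xi_T(0,y)-b(0,F_z)\big).
\]
A vertex $y$ lies outside $F_z$ for exactly $d_T(0,y)$ edges $z$. By \eqref{eq:varz}, the Cauchy--Schwarz inequality and \eqref{eq:tail},
\[
\cN(f)\le\E\sum_y\nu_0(y)\,d_T(0,y)\big(|\xi_T(0,y)|+K_0\big)^2\le C\rho\,\E K_0^2\le\Lambda\ell L^2 .
\]

Finally, let $e=(x,x')\in T$, and let $F\ni x$ and $F'\ni x'$ be the components of $T-e$. With $p=\nu_x(F')$ and $p'=\nu_{x'}(F')$, we have
\[
\grad f(e)=(p'-p)\big(\xi(e)+b(x',F')-b(x,F)\big),\qquad\frac{p'}{1-p'}=e^{2/\ell}\frac p{1-p}.
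\]
It follows that $(p'-p)^2\le C\ell^{-2}p(1-p)$. Also
\[
p(1-p)=\Big(\sum_yw(x,y)\Big)^{-2}\sum_{y\in F,\,y'\in F'}w(y,y').
\]
W.o.p.\ we have $\sum_yw(x,y)\ge V/\Lambda$ and $K_x+K_{x'}\le\Lambda L$, while $|\grad f(e)|\le C\rho$ always. Each pair $y,y'$ is separated by $d_T(y,y')$ edges of $T$. Summing over $e$, we get
\[
\cD(f)\le L^{-10}+\frac{\Lambda L^2}{\ell^2V^2}\,\E\sum_yd_T(0,y)\,w(0,y)\le\frac{\Lambda L^2}{V\ell},
\]
where the last step uses \eqref{eq:tail} and $\E|B_T(0,\rho)|\le\Lambda V$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:all}]
Choose $L=\max\{L_0,\lceil s^{1/(D+\beta)}\rceil\}$. For fixed $\mu$ this takes finitely many values, so $n_0$ can be chosen independently of $t$. We have
\begin{equation}\label{eq:scales}
V\ell\asymp s,\qquad\mu s\lesssim\ell^{-1},\qquad\frac ts\,L^2\asymp t^{2/(D+\beta)}+\mu^\kappa t .
\end{equation}
Since $t\ge s$, Proposition \ref{p:upper} gives $\mathcal K(t)\lesssim\Lambda L^2t/s$. Lemma \ref{l:var} completes the proof.
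\end{proof}

\section{Lower bound: proof of the first inequality in Theorem \ref{t:all}}\label{s:lower}

\subsection{Thinning and the contracted network}
Let $H$ be the forest obtained by deleting each edge of $T$ independently with probability $\epsilon:=1/\ell$. We call its components \emph{pieces}. The piece containing $x$ is denoted by $A(x)$, and $\partial A$ is the set of edges of $\T$ with exactly one endpoint in $A$. Write $\mathsf t(\cdot)$ for the number of spanning trees of a multigraph, and $\T/h$ for the torus with the forest $h$ contracted. Then
\begin{equation}\label{eq:lawH}
\p(H=h)=\frac{\mathsf t(\T/h)}{\mathsf t(\T)}\,(1-\epsilon)^{|h|}\epsilon^{N-1-|h|},
\end{equation}
and given $H$, the set $T\setminus H$ is a uniform spanning tree of $\T/H$.

\begin{lemma}\label{l:poincare}
Every test function satisfies $\Var f(0,T)\le\cN(f)$ and $\E\Var(f(0,T)\,|\,H)\le\epsilon\,\cN(f)$.
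\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{ALOV}, the discrete-time bases-exchange walk of a matroid of rank $r$ has spectral gap at least $1/r$. For the uniform spanning tree of any finite connected multigraph, this says that $\Var h\le\E\sum_z\Var_zh$ for all $h$. Applying it to $\T$ gives the first claim. An update of $z\in T\setminus H$ is the same operation in $\T/H$ as in $\T$. So applying it to $\T/H$ gives
\[
\E\Var(h(T)\,|\,H)\le\E\sum_{z\in T\setminus H}\Var_zh=\epsilon\,\E\sum_{z\in T}\Var_zh. \qedhere
\]
\end{proof}

The conductivity of the torus with a forest $h$ short-circuited is
\[
a(h):=\min\Big\{\frac1N\sum_{e\in E(\T)}\grad g(e)^2\ :\ g:\T\to\mathbb R,\ \grad g=0\text{ on }h\Big\}.
\]
The constraint can be met with $|g|\le N$, so $a(h)\le CN^2$. Since $\xi$ is orthogonal to all gradients, $a(\emptyset)=1$.

\begin{lemma}\label{l:identity}
For every $\epsilon\in(0,1]$ we have $1-(1-\epsilon)^n\le\epsilon\,\E a(H)\le1$.
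\end{lemma}

\begin{proof}
A \emph{unicycle} is a connected spanning subgraph $U$ with exactly one cycle $C_U$. Let $K$ be a finite connected multigraph, with loops allowed, and let $\alpha$ be an antisymmetric function on its oriented edges. Writing $\alpha(C_U)$ for the sum of $\alpha$ around $C_U$, we claim that
\begin{equation}\label{eq:CB}
\min_v\sum_e\big(\alpha(e)+\nabla v(e)\big)^2=\frac1{\mathsf t(K)}\sum_U\alpha(C_U)^2 .
\end{equation}
Let $I$ be the edge-vertex incidence matrix with one column removed. The left side is the Gram determinant of the columns of $(I,\alpha)$ divided by that of $I$, and the latter equals $\mathsf t(K)$. Expand the former by the Cauchy--Binet formula. A maximal minor of $(I,\alpha)$ vanishes unless its rows form a unicycle $U$. In that case, adding up the rows along $C_U$ shows that it equals $\pm\alpha(C_U)$. This proves \eqref{eq:CB}.

Apply \eqref{eq:CB} to $K=\T/h$ and $\alpha=\grad g$, where $g$ is any function with $\grad g=0$ on $h$. The unicycles of $\T/h$ correspond to the unicycles of $\T$ that contain $h$, so
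\[
N\,\mathsf t(\T/h)\,a(h)=\sum_{U\supset h}\xi(C_U)^2 .
\]
Now use \eqref{eq:lawH}. A unicycle of $\T$ has $N$ edges, and hence
\begin{align*}
N\epsilon\,\E a(H)&=\frac1{\mathsf t(\T)}\sum_U\xi(C_U)^2\sum_{h\subset U,\ h\not\supset C_U}(1-\epsilon)^{|h|}\epsilon^{N-|h|}\\
&=\frac1{\mathsf t(\T)}\sum_U\xi(C_U)^2\big(1-(1-\epsilon)^{|C_U|}\big).
\end{align*}
If $\xi(C_U)\ne0$, then $|C_U|\ge n$. The case $h=\emptyset$ gives $\sum_U\xi(C_U)^2=N\mathsf t(\T)$, and the lemma follows.
\end{proof}

\subsection{Heavy pieces and good vertices}
We will need an upper bound on the boundary of a piece. For $d\ge4$ the trivial bound $|\partial A|\le2d|A|$ is enough. For $d=2,3$ we use the following lemma.

\begin{lemma}\label{l:broken}
Let $d\in\{2,3\}$. W.o.p., at most $\Lambda L^{d+\beta-2}$ of the edges $(x,x+e_i)$ with $x\in B(0,L)$ have their endpoints in different pieces.
\end{lemma}

\begin{proof}
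Call the edge $(x,y)$, $y=x+e_i$, \emph{$r$-broken} if no path of $H$ inside $B(x,r)$ joins $x$ to $y$. Let $\pi(r)$ be the probability of this event. We first show that
\begin{equation}\label{eq:pi}
\pi(r)\le\Lambda r^{\beta-2},\qquad\forall r\in[1,L].
\end{equation}

Let $S^1,S^2$ be independent simple random walks from $x$, stopped on leaving the Euclidean ball of radius $r$. Let $\Es(r)$ be the probability that $S^2$ avoids the loop-erasure of $S^1$ at all positive times. It is known that $\Es(r)\asymp r^{\beta-2}$; see \cite{BM10,Law} for $d=2$ and \cite{LSh} for $d=3$. The two walks stop at the same vertex with probability at most $Cr^{1-d}\le Cr^{\beta-2}$. By Wilson's algorithm, the wired spanning tree of this ball therefore fails to join $x$ to $y$ inside the ball with probability at most $Cr^{\beta-2}$.

Let $\varrho$ be the least integer such that the path from $x$ to $y$ in $T$ lies in $B(x,\varrho)$. Since $T$ dominates the wired tree, $\p(\varrho>r)\le Cr^{\beta-2}$. W.o.p., \eqref{eq:balls} holds around every vertex of $B(x,L)$. In that case, for $r\le L$, a family of disjoint intrinsic balls of radius $r^\beta$ centered in $B(x,r)$ has at most $\Lambda$ members, by comparison of volumes. So every path of $T$ inside $B(x,r)$ has length at most $\Lambda r^\beta$. As $\beta>1$, we conclude that
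\[
\pi(r)\le Cr^{\beta-2}+L^{-2}+\epsilon\Lambda\,\E[\varrho^\beta;\varrho\le r]\le Cr^{\beta-2}+\epsilon\Lambda r^{2\beta-2}.
\]
This proves \eqref{eq:pi}, because $\epsilon r^\beta\le1$.

We now obtain concentration by induction on the scale. Put $m=\lceil\log^2L\rceil$ and $r_k=m^k$, and let $k_*$ be the largest $k$ with $r_k\le L$. Choose $\Lambda_2\ge d$ such that $4d\,3^d\pi(r)\le\Lambda_2r^{\beta-2}$ on $[1,L]$, and set
\[
J_k:=\Lambda_2\,r_{k+1}^d\,r_k^{\beta-2}.
\]
Let $\delta_k$ be the probability that more than $J_k$ edges based in a given cube of side $r_{k+1}$ are $r_k$-broken. Clearly $\delta_0=0$.

For $1\le k\le k_*$, divide the cube into $m^d$ cubes $Q$ of side $r_k$. Let $Y_Q$ be the minimum of $J_{k-1}$ and the number of $r_k$-broken edges based in $Q$. An $r_k$-broken edge is $r_{k-1}$-broken, so the truncation changes some count with probability at most $m^d\delta_{k-1}$. Each $Y_Q$ is a decreasing function of $H$ restricted to the concentric cube of side $3r_k$. Split the cubes into $3^d$ classes, so that within a class these enlarged cubes are disjoint.

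Independent thinning preserves the negative correlation of nonnegative decreasing functions of disjoint edge sets. Also $\sum_Q\E Y_Q\le3^{-d}J_k/4$, and $e^y\le1+2y$ on $[0,1]$. For each class we thus get
\[
\p\Big(\sum_{Q\text{ in the class}}Y_Q>3^{-d}J_k\Big)\le\exp\Big(\frac{2\sum_Q\E Y_Q-3^{-d}J_k}{J_{k-1}}\Big)\le e^{-cm},
\]
since $J_k/J_{k-1}=m^{d+\beta-2}\ge m$. Hence $\delta_k\le m^d\delta_{k-1}+3^de^{-cm}$, and so $\delta_{k_*}\le CL^de^{-cm}$. Finally, $J_{k_*}\le\Lambda L^{d+\beta-2}$, the box $B(0,L)$ is covered by $3^d$ cubes of side $r_{k_*+1}$, and any edge between different pieces is $r_{k_*}$-broken.
\end{proof}

We call a piece \emph{heavy} if it has at least $V/(8\Lambda_0)$ vertices.

\begin{lemma}\label{l:good}
For each vertex $y$, the following statements hold w.o.p.
\begin{enumerate}
\item[(i)] Every path of $T$ of length $\rho$ that starts at $y$ contains an edge outside $H$ and a vertex of a heavy piece.
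\item[(ii)] $|B_T(y,4\rho)|\le\Lambda V$.
\item[(iii)] $|\partial A(y)|\le\Lambda V\ell/L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on a tree $T$ for which $|B_T(x,\ell)|\ge V/\Lambda_0$ for all $x\in B(y,\rho)$. This holds w.o.p. There are at most $(2\rho+1)^d$ paths as in (i). Each lies in $H$ with probability $(1-\epsilon)^\rho\le e^{-\log^2L}$. Each also contains $c\log^2L$ vertices $x$ whose balls $B_T(x,\ell)$ are disjoint. A given vertex of such a ball is joined to the center in $H$ with probability at least $(1-\epsilon)^\ell\ge1/4$. So with probability at least $1/7$, at least one eighth of the ball is joined to the center, and then $A(x)$ is heavy. These events are independent for disjoint balls, which proves (i).

Statement (ii) follows from Proposition \ref{p:balls}. By (i), $A(y)\subset B_T(y,\rho)$. For $d\ge4$ we have $\ell=L^2$, so (iii) follows from (ii). For $d\le3$, Proposition \ref{p:balls} gives $A(y)\subset B(y,\Lambda L)$ w.o.p., and (iii) follows by applying Lemma \ref{l:broken} to a cover of this box by translates of $B(0,L)$.
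\end{proof}

A vertex $x$ is \emph{good} if (i)--(iii) hold for all $y\in B(x,L^3)$. Every vertex is good w.o.p.

\subsection{Proof of the lower bound}
The following proposition is the converse of Proposition \ref{p:upper}.

\begin{proposition}\label{p:lower}
Every test function $f$ satisfies
\[
V\ell\,\cD(f)+\min\{\ell^{-1}\cN(f),\|f\|^2\}\ge L^2/\Lambda .
\]
\end{proposition}

\begin{proof}
Denote the minimum in the statement by $\mathsf m(f)$.

\smallskip
\emph{Step 1: truncation.} We may assume that $\E f(0,T)=0$. Then $\|f\|^2\le\ell\,\mathsf m(f)$ by Lemma \ref{l:poincare}. Let $\tilde f$ be the truncation of $f$ at the levels $\pm M$, where $M:=L^4$. Clearly $\mathsf m(\tilde f)\le\mathsf m(f)$. On each edge, $\grad\tilde f$ is a convex combination of $\grad f$ and $\xi$, and it equals $\grad f$ unless $|f|>M$ at an endpoint. Since $V\ell^2\le M^2$, it follows that
\[
V\ell\,\cD(\tilde f)\le V\ell\big(\cD(f)+2d\|f\|^2/M^2\big)\le V\ell\,\cD(f)+2d\,\mathsf m(f).
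\]
It is therefore enough to treat test functions with $|f|\le M$.

For such an $f$, put
\[
g(x):=\E[f(x,T)\,|\,H],\qquad u(x):=g(x)-f(x,T).
\]
By Lemma \ref{l:poincare}, $\E u(x)^2\le\mathsf m(f)$ for all $x$. Define the $H$-measurable functions
\[
\bar g(x):=\frac1{|A(x)|}\sum_{y\in A(x)}\big(g(y)+\xi_T(x,y)\big),\qquad\alpha:=\grad\bar g .
\]
Then $\alpha=0$ on $H$. If $\gamma$ is a path of $T$ from a piece $A$ to a piece $A'$, then the sum of $\alpha$ along $\gamma$ is
\begin{equation}\label{eq:link}
\alpha(\gamma)=\frac1{|A||A'|}\sum_{y\in A,\,y'\in A'}\big(\xi_T(y,y')+g(y')-g(y)\big).
\end{equation}

\smallskip
\emph{Step 2: from the contracted network to the tree.} Let $R:=L^{12}$. Let $\Gamma$ be the set of vertices that have a coordinate, taken in $\{0,\dots,n-1\}$, divisible by $R$. The components of $\T\setminus\Gamma$ are boxes of side less than $R$, which we call \emph{cells}. The role of $\Gamma$ is to keep the construction local, uniformly in $n$.

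A piece is \emph{terminal} if it is heavy or meets $\Gamma$. A \emph{link} is a path of $T$ that joins two different terminal pieces and whose interior vertices lie in non-terminal pieces. For terminal $A$, let $\Delta(A)$ be the maximum of $|\alpha(\gamma)|$ over the links that start in $A$. Set $\Delta(A)=0$ if there is no such link or if $A$ is not terminal.

Let $\mathcal G$ be the event that every piece has intrinsic diameter at most $n/10$. We claim that on $\mathcal G$,
\begin{equation}\label{eq:claim}
2N\,a(H)\le\sum_A|\partial A|\;\E[\Delta(A)^2\,|\,H].
\end{equation}

On $\mathcal G$, the function $\alpha$ vanishes on every edge with both endpoints in one piece. Indeed, such an edge either lies in $H$ or closes a cycle of length less than $n$ with $H$. Consider the random walk on pieces that leaves a piece $A$ along a uniform edge of $\partial A$. Let $\omega$ be its path up to the first positive time at which it is in a terminal piece. Set $v(A)=0$ for terminal $A$, and $v(A)=\mathbf E_A[\alpha(\omega)]$ otherwise.

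The function $\alpha':=\grad(\bar g+v)$ vanishes inside the pieces, so $\sum_e\alpha'(e)^2\ge Na(H)$. By the Markov property, $\alpha'$ has mean zero on the edges leaving any non-terminal piece. If $\omega$ starts in a terminal piece, then $\alpha(\omega)=\alpha'(\omega)$, and the latter is a sum of orthogonal increments. Start $\omega$ from the measure that gives weight $|\partial A|$ to each terminal piece $A$. This is the restriction of a stationary measure, so by Kac's formula each oriented edge between pieces is traversed once on average. Hence
\begin{equation}\label{eq:kac}
\sum_{A\text{ terminal}}|\partial A|\;\mathbf E_A[\alpha(\omega)^2]=2\sum_e\alpha'(e)^2\ge2N\,a(H).
\end{equation}

Now fix a terminal piece $A$, and continue the walk from $A$ until it has visited all pieces. By the Aldous--Broder theorem \cite{Ald,Bro}, the edges of first entrance form a uniform spanning tree of $\T/H$. We may thus couple the walk with $T$ so that these edges are $T\setminus H$. If $\omega$ ends in $A'\ne A$, then $T$ contains a link $\gamma$ from $A$ to $A'$ that uses only pieces visited by $\omega$.

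The non-terminal pieces visited by $\omega$ lie in a single cell. On $\mathcal G$, all pieces visited by $\omega$ therefore lie in a box of side less than $n/2$. On that box $\xi$ is a gradient, so $\alpha$ is the gradient of a function that is constant on each of these pieces. It follows that $\alpha(\omega)=\alpha(\gamma)$ if $A'\ne A$, and $\alpha(\omega)=0$ if $A'=A$. In both cases $|\alpha(\omega)|\le\Delta(A)$, so \eqref{eq:kac} implies \eqref{eq:claim}.

We have $\p(\mathcal G^c)\le CN^2(1-\epsilon)^{n/10}$ and $a(H)\le CN^2$. For large $n$, Lemma \ref{l:identity} and \eqref{eq:claim} therefore give
\begin{equation}\label{eq:W}
\ell\le\frac1N\sum_x\E W(x),\qquad\text{where}\quad W(x):=\frac{|\partial A(x)|}{|A(x)|}\,\Delta(A(x))^2\le2d\,\Delta(A(x))^2 .
\end{equation}

\smallskip
\emph{Step 3: estimating $W$.} We distinguish three cases.

\smallskip
\emph{Case I: $x$ is not good.} Let $k_x$ be the least integer $k\ge R+2$ such that all pieces meeting $B(x,2k)$ have intrinsic diameter at most $k$. The interior of a link lies in one cell. So any link from $A(x)$ ends in $B(x,2k_x)$, and the sum of $\xi$ along it is at most $R+2$ in absolute value. By \eqref{eq:link}, $\Delta(A(x))\le2M+3k_x$. Counting paths of $T$ gives $\p(k_x>k)\le Ck^{2d}(1-\epsilon)^{k/2}$ for $k\ge R+2$. Hence $\E W(x)^2\le CR^4$, uniformly in $n$. Since $x$ is good w.o.p., the Cauchy--Schwarz inequality shows that this case contributes at most $1$ to the right side of \eqref{eq:W}.

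\smallskip
In the remaining cases $x$ is good, and we may assume that $A=A(x)$ is terminal. By Lemma \ref{l:good}(i), $A\subset B_T(x,\rho)$, and every link $\gamma$ from $A$ has length at most $\rho+1$. For the same reason, the piece $A'$ in which $\gamma$ ends is contained in $\mathcal B_x:=B_T(x,4\rho)$.

\smallskip
\emph{Case II: $x$ is good and within distance $4\rho$ of $\Gamma$.} By \eqref{eq:link}, $W(x)\le2d(2M+8\rho)^2\le CM^2$. The proportion of vertices within distance $4\rho$ of $\Gamma$ is at most $C\rho/R$. So this case contributes at most $CM^2\rho/R\le1$.

\smallskip
\emph{Case III: $x$ is good and at distance more than $4\rho$ from $\Gamma$.} Now $A$ and $A'$ are both heavy. The summand in \eqref{eq:link} equals $u(y')-u(y)$ plus the sum of $\grad f$ along the path from $y$ to $y'$ in $T$. That path lies in $\mathcal B_x$ and has length at most $8\rho$. The Cauchy--Schwarz inequality gives
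\[
\Delta(A)^2\le\Lambda\Big(\ell\sum_{e\in T,\ e\subset\mathcal B_x}\grad f(e)^2+\frac1V\sum_{y\in\mathcal B_x}u(y)^2\Big).
\]
By Lemma \ref{l:good}(iii), $|\partial A|/|A|\le\Lambda\ell/L^2$. By Lemma \ref{l:good}(ii), any vertex belongs to $\mathcal B_x$ for at most $\Lambda V$ good vertices $x$. The sum of $W(x)$ over the vertices in this case is thus at most
\[
\frac{\Lambda\ell}{L^2}\Big(V\ell\sum_{e\in T}\grad f(e)^2+\sum_{y\in\T}u(y)^2\Big).
\]

Inserting the three cases into \eqref{eq:W}, we arrive at
\[
\ell\le2+\frac{\Lambda\ell}{L^2}\big(V\ell\,\cD(f)+\mathsf m(f)\big).
\]
Since $\ell\ge4$, the proposition follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:all}]
Choose $L$ as in the proof of the upper bound, so that \eqref{eq:scales} holds. If $t\le\tau$, then $t=s$. If $t>\tau$, then $\mu s\asymp\ell^{-1}$. In either case, every test function satisfies
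\[
t\,\cD(f)+t\mu\,\cN(f)+\|f\|^2\ \gtrsim\ \frac ts\Big(V\ell\,\cD(f)+\min\{\ell^{-1}\cN(f),\|f\|^2\}\Big)\ \ge\ \frac ts\cdot\frac{L^2}\Lambda,
\]
by Proposition \ref{p:lower}. Lemma \ref{l:var} and \eqref{eq:scales} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $t\ge\tau$ we have $t^{2/(D+\beta)}\le\mu^\kappa t$ and $\log(3s)\asymp\log(1/\mu)$. The result is therefore a special case of Theorem \ref{t:all}.
\end{proof}

\end{document}
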